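\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcounter{pa}[section]
\newcommand{\pa}{\medskip\stepcounter{pa}\noindent{\bf\arabic{pa}.}\ }
\def\A{\mathbb A}\def\T{\mathbb T}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\E{\mathbb E}\def\P{\mathbb P}
\def\ka{\kappa}\def\al{\alpha}\def\ph{\varphi}\def\eps{\varepsilon}\def\sig{\sigma}
\def\bu{{\bf u}}\def\Var{{\rm Var}}\def\osc{{\rm osc}}
\def\norm#1{\Vert#1\Vert}

\begin{document}

\title{Generic ergodicity and diffusion without cusp\\ for Hamiltonian systems forced by many frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Hamiltonians $H(\omega t,x)$, where $\omega\in\R^m$ is a fixed Diophantine vector and $H$ is of class $C^\ka$ on $\T^m\times M$. The integer $\ka\geq2$ is arbitrary. When $m\geq 2\ka+2$, we prove that the ergodic hypothesis holds for a residual and prevalent set of such Hamiltonians, on any closed connected symplectic manifold $M$, and also on any bounded invariant domain. No smallness, convexity or hyperbolicity is assumed.

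For perturbations of a convex integrable system on $\A^n$ and $m\geq\ka+2$, diffusion orbits exist for an open dense subset of an ordinary ball, with no cusp. For $m$ larger, but still linear in $\ka$, almost every system on a closed manifold has positive metric entropy, and the actions of almost every system of kicked rotators obey a nondegenerate central limit theorem.
\end{abstract}

\section{The main results}

We write $\A^n=\T^n\times\R^n$, with angle-action coordinates $(\theta,r)$.

\pa Arnold conjectured that, with at least three degrees of freedom, a generic small perturbation of an integrable system has orbits which travel between any two regions of an unperturbed energy level \cite{A94}. Following Mather \cite{Mat04}, the known theorems concern {\em cusp-generic} perturbations: a generic direction is chosen first, and the size is small in terms of that direction. See \cite{Mar,KZ,CX} for convex systems, and the recent preprint \cite{Gu} for analytic systems without convexity.

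These theorems leave two questions aside. The first is whether diffusion is generic in the ordinary sense, in a full ball. The second is whether the instability concerns most orbits, as in the ergodic hypothesis and in Chirikov's picture of a true diffusion of the actions \cite{Ch}.

To prove genericity in the ordinary sense one has to perturb systems whose dynamics is unknown. For transitivity this is done by connecting lemmas, in the $C^2$ topology on Hamiltonians \cite{ABC,BFRV}. In high regularity, ergodicity is obstructed by KAM theory \cite{MM}. We answer both questions in every finite class $C^\ka$, for systems which depend quasi-periodically on time with sufficiently many frequencies.

\pa Throughout, $\ka\geq2$ is an integer, $m=k+1$ and $\omega=(\al,1)$; the last normalization is a choice of time unit. We assume that the components of $\omega$ are rationally independent and that for every $d<k$ there is $c_d>0$ with
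\begin{equation}\label{eq:dio}
{\rm dist}(s\al,\Z^k)\geq c_d\,s^{-1/d},\qquad s=1,2,\dots
\end{equation}
By the Borel--Cantelli lemma, almost every $\al\in\R^k$ has these properties.

Let $M$ be a symplectic manifold of dimension $2n\geq2$, with Liouville measure $\mu$. A function $H\in C^\ka(\T^m\times M)$ defines the flow
$$
\dot\ph=\al,\qquad \dot t=1,\qquad \dot x=X_{H(\ph,t,\cdot)}(x),\qquad (\ph,t)\in\T^k\times\T,
$$
which preserves $d\ph\,dt\,d\mu$. Its return map to $\{t=0\}$ is denoted by $F$.

A Borel subset $E$ of a Banach space is {\em shy} when there is a compactly supported probability measure for which all translates of $E$ are null. A set is {\em prevalent} when its complement lies in a shy set. Countable unions of shy sets are shy, and prevalent sets are dense \cite{HSY}. We call a property {\em typical} when it holds on a set which is both residual and prevalent.

\pa Let $U\subset M$ be a nonempty connected open set with compact closure. Let $C_0^\ka(\T^m\times U)$ be the closure, in the $C^\ka$ norm, of the compactly supported functions. Our main result is the following.

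\begin{thm}\label{t:erg}
Assume $m\geq2\ka+2$. Let $H_0$ be any $C^\ka$ Hamiltonian whose flow leaves $\T^m\times U$ invariant. Then for typical $f\in C^\ka_0(\T^m\times U)$, the flow of $H_0+f$ is ergodic on $\T^m\times U$.

In particular, if $M$ is closed and connected, the typical $H\in C^\ka(\T^m\times M)$ is ergodic.
\end{thm}

One may take for $H_0$ any integrable Hamiltonian $h(r)$, and $U=\T^n\times D$ with $D$ a bounded domain. Almost every orbit of $h+f$ is then dense in $\T^n\times D$, and spends in each region a fraction of time proportional to its volume.

The next statement is in the setting of \cite{Mar}. We write $C^\ka_b$ for the Banach space of functions on $\T^m\times\A^n$ with continuous and bounded derivatives up to order $\ka$, and $B^\ka(\eps)$ for its ball of radius $\eps$ about $0$.

\begin{thm}\label{t:diff}
Let $h\in C^\ka(\R^n)$.
\begin{enumerate}
\item[{\rm(i)}] Assume that $m\geq\ka+2$ and that the Hessian of $h$ is positive definite. Let $O_1,\dots,O_l$ be nonempty open subsets of $\R^n$. There is a constant $\eps_0>0$ such that the set of $f$ for which $h+f$ has an orbit meeting each $\T^n\times O_i$ is open and dense in $B^\ka(\eps_0)$.
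\item[{\rm(ii)}] Assume only that $m\geq2\ka+2$. For typical $f\in C^\ka_b$, almost every forward orbit of $h+f$ is unbounded.
\end{enumerate}
\end{thm}

\pa The method also describes the statistics of the motion. The forcing angles cannot mix, so mixing is understood relatively to them.

\begin{thm}\label{t:mix}
Let $M$ be closed and connected. The following holds for a prevalent set of $H\in C^\ka(\T^m\times M)$.
\begin{enumerate}
\item[{\rm(i)}] If $m\geq2\ka+2$, then $\int v_1\cdot v_2\circ F^T\,d\ph\,d\mu\to0$ as $T\to\infty$, for all $v_1,v_2\in L^2(\T^k\times M)$ with $\int_Mv_2\,d\mu\equiv0$.
\item[{\rm(ii)}] If $\ka\geq3$ and $m\geq6\ka+2$, then almost every orbit has a positive Lyapunov exponent, and $F$ has positive metric entropy.
\end{enumerate}
\end{thm}

Finally, consider $n$ rotators with quasi-periodic kicks, a classical version of the model of \cite{CGS}:
\begin{equation}\label{eq:kick}
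r_{s+1}=r_s+\nabla_\theta V(\ph+s\al,\theta_s),\qquad \theta_{s+1}=\theta_s+r_{s+1}.
\end{equation}

\begin{thm}\label{t:clt}
Assume $m\geq20\ka+2$, and let $(\ph,\theta_0,r_0)$ be uniformly distributed in $\T^k\times\T^n\times[0,1]^n$. For a prevalent set of $V\in C^\ka(\T^k\times\T^n)$, the vector $(r_T-r_0)/\sqrt T$ converges in law to a centered Gaussian with positive definite covariance matrix.
\end{thm}

Since prevalent sets are dense, this includes arbitrarily small potentials.

\pa We state plainly what is not proved. We do not remove the cusp for autonomous or time-periodic systems. Our proofs use the fact that the perturbation does not act back on the forcing angles.

Moreover, our results lie below the regularity threshold of KAM theory, and their mechanism is not Arnold's. This cannot be avoided for such conclusions. For $n=1$ and $\ka$ large in terms of $m$, invariant tori confine the orbits. The quasi-periodic twist theorem of \cite{HLL} requires a number of derivatives which is linear in the number of frequencies. We make no claim that our constants are optimal.

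\pa Let us describe the method and its sources. By (\ref{eq:dio}), the forcing angles need a time close to $\rho^{-k}$ to come back to a cell of size $\rho$. A $C^\ka$ perturbation can take independent values of size $\sig\approx\rho^\ka$ on these cells. Until the first return, the system is therefore a Markov chain with noise $\sig$. Because volume is preserved, this chain mixes in time $\sig^{-2}$, {\em whatever the unperturbed dynamics is}. When $k>2\ka$, it mixes before it returns. We superpose all the scales $\rho$. To study a given time interval we use one scale only, and treat all the others as part of the unperturbed system.

The idea that frozen disorder acts as noise along a self-avoiding path comes from the theory of stochastic acceleration \cite{KP}; see \cite{EGH} for a multiscale version. Our proof of Theorem~\ref{t:mix}(ii) combines Furstenberg's spectral argument \cite{Fu} with a doubling of scales in the spirit of \cite{GS}. For exponents produced by genuine noise, see \cite{BXY}. Theorem~\ref{t:diff}(i) uses Mather's device of a time-dependent cohomology class \cite{Mat93}.

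The closest results that we know are of two kinds. Minimal or ergodic skew products are obtained in \cite{GW,Po} as limits of conjugates of trivial ones, in the $C^0$ class or with a frequency produced by the construction. Diffusion under quasi-periodic forcing \cite{DLS}, and large transitive or ergodic sets \cite{NP,Pa}, are obtained from a hyperbolic structure of the unperturbed system. Here the frequency is prescribed and the system to be perturbed is arbitrary.

\pa Section~\ref{s:set} introduces the perturbations. Section~\ref{s:one} contains the estimates at one scale. The theorems are proved in Section~\ref{s:proofs}. A Poincar\'e inequality is recalled in the Appendix.

\section{The setting}\label{s:set}

The letters $c,C$ denote positive constants. They may depend on the system to be perturbed, but not on the time, the scale or the initial condition. On $\T^k$ and on spaces of controls we use the sup norm.

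\subsection{Controlled families}

\pa Let $X$ be a Riemannian manifold with a smooth volume $\mu$. A {\em controlled family} is a $C^1$ map $(\ph,u,x)\mapsto G_{\ph,u}(x)$ from $\T^k\times\R^N\times X$ to $X$, such that each $G_{\ph,u}$ is a diffeomorphism preserving $\mu$. A function $a:\T^k\to\R^N$ then defines the skew product
$$
F_a(\ph,x)=\big(\ph+\al,\,G_{\ph,a(\ph)}(x)\big).
$$
Given $(\ph,x_0)$, we always write
$$
u_s=a(\ph+s\al),\qquad x_{s+1}=G_{\ph+s\al,u_s}(x_s).
$$
For $\bu=(u_0,\dots,u_{L-1})$, set $G_{\ph,\bu}=G_{\ph+(L-1)\al,u_{L-1}}\circ\dots\circ G_{\ph,u_0}$. The family is {\em transverse over} a compact set $K$, with data $L\in\{1,2\}$ and $\delta>0$, when the derivative $\partial_\bu G_{\ph,\bu}(x)$ is onto as soon as $|\bu|\leq\delta$ and $G_{\ph,\bu}(x)\in K$.

\pa {\bf Hamiltonian flows.} Let $H=H_0+f$ be as in Theorem~\ref{t:erg}, \ref{t:diff} or \ref{t:mix}. In Theorem~\ref{t:diff} we set $H_0=h$ and $U=\A^n$; in Theorem~\ref{t:mix} we set $H_0=0$ and $U=M$. In Theorem~\ref{t:erg} the field $X_f$ vanishes on $\partial U$, so $U$ remains invariant. In Theorem~\ref{t:diff} the flow is complete because $\dot r$ is bounded.

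Fix a compact set $K\subset U$. Choose smooth functions $g=(g_1,\dots,g_N)$, compactly supported in $U$, whose $2$-jets span all $2$-jets at each point of $K$. Choose a smooth function $\psi\geq0$ with integral $1$, supported in $]1-\tau,1[$. Let $G_{\ph,u}$ be the map from time $0$ to time $1$ of the Hamiltonian
$$
H(\ph+t\al,t,x)+\psi(t)\langle u,g(x)\rangle .
$$
For $a\in C^\ka(\T^k,\R^N)$, the formula
$$
P_a(\ph,t,x)=\psi(t)\,\langle a(\ph-t\al),g(x)\rangle,\qquad 0\leq t\leq1,
$$
defines a function on $\T^m\times M$ with $\norm{P_a}_\ka\leq C\norm a_\ka$. The return map of $H+P_a$ is $F_a$.

\begin{lemma}\label{l:trans}
Given $R$, there are $\tau,\delta>0$ such that for $\norm f_\ka\leq R$ this family is transverse over $K$, with data $L=1$ and $\delta$. If $\ka\geq3$, the family of tangent maps is transverse, with the same data, over any compact set of nonzero vectors based in $K$.
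\end{lemma}

\begin{proof}
Near $K$, the flow between the times $1$ and $t\in[1-\tau,1]$ is $O(\tau+\delta)$-close to the identity in the $C^1$ norm, and in the $C^2$ norm if $\ka\geq3$. By variation of constants,
$$
\partial_uG_{\ph,u}(x)\cdot u'=X_{\langle u',g\rangle}\big(G_{\ph,u}(x)\big)+O(\tau+\delta)|u'|.
$$
This is onto for small $\tau,\delta$. The same formula holds on the tangent bundle, at unit vectors, with the lifted vector field. In a Darboux chart, the lift of $X_\phi$ at a vector $\zeta$ is $(J\nabla\phi,\,J\,D^2\phi\,\zeta)$. When $\zeta\neq0$ it takes every value as the $2$-jet of $\phi$ varies. Homogeneity in $\zeta$ gives the last claim.
\end{proof}

\pa {\bf Kicked rotators.} Fix $V_0\in C^\ka(\T^k\times\T^n)$, and let $g$ consist of the functions $\cos2\pi\theta^i$ and $\sin2\pi\theta^i$, $1\leq i\leq n$. Let $G_{\ph,u}$ be one step of (\ref{eq:kick}) with the potential $V_0(\ph,\cdot)+\langle u,g\rangle$, and set $P_a=\langle a(\ph),g(\theta)\rangle$. This family commutes with the integer translations in $r$, so it acts both on $\A^n$ and on $\T^{2n}$.

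It is transverse over every compact set, with $L=2$ and any $\delta$. Indeed $u_0$ moves $\theta_2-r_2=\theta_1$ in any direction, while $u_1$ fixes $\theta_1$ and moves $r_2$ in any direction.

\subsection{Random controls}

\pa Fix a smooth function $\chi:\R^k\to[0,1]$, supported in $]-1,1[^k$ and equal to $1$ on $[-\frac12,\frac12]^k$. For $j\geq2$ set
$$
\rho_j=2^{-j},\qquad \sig_j=\delta'j^{-2}\rho_j^\ka .
$$
Let the variables $\xi_{j,z}$ be independent and uniform in $[-1,1]^N$, and define
\begin{equation}\label{eq:a}
a(\ph)=\sum_{j\geq2}\ \sum_{z\in\rho_j\Z^k/\Z^k}\sig_j\,\chi\Big(\frac{\ph-z}{\rho_j}\Big)\,\xi_{j,z}.
\end{equation}
A point lies in at most $2^k$ supports of scale $j$, so the $j$-th term has $C^\ka$ norm at most $C\delta'j^{-2}$. The law of $P_a$ therefore has compact support. We choose $\delta'>0$ so small that $|a|\leq\delta$ and $\norm{P_a}_\ka\leq1$ for all values of the variables.

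This law will be used to prove shyness. It suffices to treat the part of an exceptional set which lies in a ball of radius $R$. Only the translates $f+P_a$ with $\norm f_\ka\leq R+1$ can meet it, and Lemma~\ref{l:trans} gives one choice of $\tau,\delta$ for all of them. {\em It is thus enough to fix $f$ (or $V_0$) and to prove the desired property for almost every $a$.} All our exceptional sets are Borel, being defined by countably many limits of continuous or semicontinuous functions of $f$.

\pa We denote by $\P_j$ and $\E_j$ the probability and expectation with respect to the variables of scale $j$, all other scales being fixed. In each argument we choose an exponent $b$ with $2\ka<b<k$, and we attach to a time $T$ the scale
\begin{equation}\label{eq:scale}
j=j(T)=\lceil b^{-1}\log_2T\rceil,\qquad \rho=\rho_j\asymp T^{-1/b},\qquad \sig=\sig_j=T^{-\ka/b+o(1)} .
\end{equation}
Thus $\sig^2T$ grows like a positive power of $T$.

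\begin{lemma}\label{l:ind}
For $T$ large and every $\ph$, the controls $u_0,\dots,u_{3T}$ are independent under $\P_j$. Each of them has the form $u_s=u_s^0+\sig\xi_s$, where $\xi_s$ is uniform in $[-1,1]^N$ and independent of $u^0_s$, and $|u^0_s|\leq\delta$.
\end{lemma}

\begin{proof}
Apply (\ref{eq:dio}) with $b<d<k$. For $T$ large, the points $\ph+s\al$, $0\leq s\leq3T$, are $2\rho$-separated. They therefore involve disjoint sets of variables of scale $j$. Take for $\xi_s$ the variable of a cell whose bump equals $1$ at $\ph+s\al$.
\end{proof}

\section{Perturbation at one scale}\label{s:one}

\subsection{A perturbative lemma for transfer operators}

For $w\in L^2_{\rm loc}(X)$, set $\osc_K(w)=\inf_{z\in\mathbb C}\int_K|w-z|^2d\mu$. Let $q=\dim X$.

\begin{lemma}\label{l:var}
Let the family be transverse over a compact connected set $K$, and let $K'$ be a compact neighborhood of $K$. Let $|\bu^0|\leq\delta$, and let $\bu$ be uniform in the cube with center $\bu^0$ and half-side $\sig$. For $\sig$ small, the following holds uniformly in $\ph$ and $\bu^0$.
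\begin{enumerate}
\item[{\rm(a)}] If $p=G_{\ph,\bu^0}(x)\in K$, the range of the random point $G_{\ph,\bu}(x)$ contains $B(p,c\sig)$ and is contained in $B(p,C\sig)$. Its density is at most $C\sig^{-q}$, and at least $c\sig^{-q}$ on $B(p,c\sig)$.
\item[{\rm(b)}] For $w\in L^2_{\rm loc}(X)$,
$$
\int_{G_{\ph,\bu^0}^{-1}(K')}\Var\big[w(G_{\ph,\bu}(x))\big]\,d\mu(x)\geq c\,\sig^2\,\osc_K(w).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
After shrinking $K'$, the family is transverse over $K'$. We prove (a) for all $p\in K'$. Let $\pi$ be the orthogonal projection onto the kernel of $\partial_\bu G$ at $\bu^0$. The map $\bu\mapsto(G_{\ph,\bu}(x),\pi\bu)$ is a diffeomorphism on a ball about $\bu^0$. By compactness, the radius of the ball and the bi-Lipschitz constants are uniform. The image of the cube thus lies between two balls of radii $c\sig$ and $C\sig$, and the Jacobian is comparable to $1$. Integration over the second component gives (a).

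By (a), the variance in (b) is at least
$$
c\sig^{-2q}\iint_{B(p,c\sig)^2}|w(y)-w(y')|^2\,d\mu(y)\,d\mu(y').
$$
Integrate over $p\in K'$, using that $x\mapsto p$ preserves $\mu$. Let $K''$ be a compact neighborhood of $K$ interior to $K'$. Two points of $K''$ at distance less than $c'\sig$ both lie in $B(p,c\sig)$ for a set of $p$ of measure at least $c\sig^q$. The integral in (b) is therefore at least
$$
c\sig^{-q}\iint_{y,y'\in K'',\ {\rm dist}(y,y')<c'\sig}|w(y)-w(y')|^2\,d\mu(y)\,d\mu(y').
$$
Lemma~\ref{l:poinc} concludes the proof.
\end{proof}

Let $Qw(x)$ be the mean of $w(G_{\ph,\bu}(x))$. Since $\mu$ is invariant, the $L^2$ norms satisfy
\begin{equation}\label{eq:id}
\norm w^2-\norm{Qw}^2=\int_X\Var\big[w(G_{\ph,\bu}(x))\big]\,d\mu(x).
\end{equation}
Hence
\begin{equation}\label{eq:gap}
\norm{Qw}^2\leq\norm w^2-c\sig^2\osc_K(w).
\end{equation}

By Lemma~\ref{l:ind}, for fixed $\ph$ the sequence $(x_s)_{s\leq3T}$ is a Markov chain under $\P_j$. Its transition operators over $L$ steps are averages, with respect to $\bu^0$, of operators of the form $Q$. By convexity they satisfy (\ref{eq:gap}), as well as any other bound on $\norm{Qw}$ which is uniform in $\ph$ and $\bu^0$. We denote them by $Q$ too.

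\subsection{Decorrelation and concentration}

\begin{lemma}\label{l:dec}
Let $U$ be invariant under the family, with $\mu(U)=1$. Assume transversality over a compact connected set $K\subset U$ with $\mu(U\setminus K)\leq\eta<1$. Fix $\ph$, and let $x_0$ have law $\mu|_U$. Let $Z$ be a function of $(x_0,u_0,\dots,u_{s-1})$ and $Z'$ a function of $(x_{s+\ell},u_{s+\ell},\dots,u_{3T})$, both bounded by $1$. Then, under $\P_j\otimes\mu$,
$$
|{\rm Cov}(Z,Z')|\leq4\sqrt\eta+Ce^{-c\sig^2\ell}.
$$
\end{lemma}

\begin{proof}
Let $w$ have zero mean on $U$, with $|w|\leq2$. If $z$ is its mean on $K$, then
$$
\norm w^2\leq\int_U|w-z|^2d\mu\leq\osc_K(w)+16\eta .
$$
By (\ref{eq:gap}),
$$
\norm{Qw}^2-16\eta\leq(1-c\sig^2)\big(\norm w^2-16\eta\big).
$$
The function $Qw$ again has zero mean and is bounded by $2$, so this can be iterated. The image $w'$ of $w$ by the transition operator over $\ell$ steps thus satisfies $\norm{w'}\leq4\sqrt\eta+Ce^{-c\sig^2\ell}$.

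Every $x_s$ has law $\mu$. Let $w(x_{s+\ell})$ be the conditional expectation of $Z'-\E Z'$ given $(x_0,u_0,\dots,u_{s+\ell-1})$. Then ${\rm Cov}(Z,Z')=\E[Z\,w'(x_s)]$, and the bound follows.
\end{proof}

The next lemma passes from averages over the scale $j$ to almost every individual system.

\begin{lemma}\label{l:conc}
For each $T$, let $Y_T(\ph)$ be a deterministic Borel function of $(\ph,u_0,\dots,u_{3T})$, bounded by a constant $M_T$. Then almost surely
$$
\int Y_T\,d\ph-\E_{j(T)}\int Y_T\,d\ph=O(M_T\,T^{-\beta})\qquad\text{for every }\ \beta<\frac{k-b}{2b}.
$$
\end{lemma}

\begin{proof}
Let $\Delta\subset\T^k$ be the $2\rho$-neighborhood of $\{s\al:|s|\leq3T\}$. Its measure is $|\Delta|\leq CT^{1-k/b}$. If $\ph-\ph'\notin\Delta$, then $Y_T(\ph)$ and $Y_T(\ph')$ involve disjoint sets of variables of scale $j$.

The moment of order $2p$ of our difference is an integral over $(\ph_1,\dots,\ph_{2p})$ of the expectation of a product of centered variables. Join $i$ and $i'$ when $\ph_i-\ph_{i'}\in\Delta$. The integrand vanishes if this graph has an isolated vertex. Otherwise the graph contains a forest with $p$ edges, which happens on a set of measure at most $C_p|\Delta|^p$. The moment is therefore at most $C_pM_T^{2p}\,T^{-p(k-b)/b}$. Markov's inequality with $p$ large and the Borel--Cantelli lemma conclude the proof.
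\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

\subsection{Ergodicity: proof of Theorem~\ref{t:erg}}

Normalize $\mu(U)=1$. It suffices to prove that the return map $F$ is ergodic. Let $\Pi_f$ be the orthogonal projection of $L^2(\T^k\times U)$ onto the functions invariant under the return map of $H_0+f$.

Let $v$ be a real continuous function on $\T^k\times\overline U$, with $|v|\leq1$ and $\int_Uv\,d\mu\equiv0$. By von Neumann's theorem,
\begin{equation}\label{eq:vn}
\norm{\Pi_fv}=\inf_T\Big\Vert\frac1T\sum_{s<T}v\circ F^s\Big\Vert .
\end{equation}
So $\norm{\Pi_fv}$ is upper semicontinuous in $f$, and $\{f:\Pi_fv=0\}$ is a $G_\delta$ set.

Fix $0<\eta<1$ and a compact connected set $K\subset U$ with $\mu(U\setminus K)\leq\eta$. Use the random perturbation attached to $K$. Since $k>2\ka$, an exponent $b$ can be chosen. Set
$$
Y_T(\ph)=\int_U\Big|\frac1T\sum_{s<T}v(\ph+s\al,x_s)\Big|^2d\mu(x_0).
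$$
Lemma~\ref{l:dec} gives $\E_jY_T\leq4\sqrt\eta+C/(\sig^2T)$. By Lemma~\ref{l:conc} and (\ref{eq:vn}), almost surely
$$
\norm{\Pi_{f+P_a}v}^2\leq4\sqrt\eta .
$$
Hence $\{f:\norm{\Pi_fv}^2>4\sqrt\eta\}$ is shy. Let $\eta$ tend to $0$ along a sequence. We find that $\{f:\Pi_fv=0\}$ is prevalent, hence dense, hence residual.

Countably many such functions $v$ span a dense subspace of the orthogonal complement of the functions of $\ph$. For typical $f$, every invariant function therefore depends on $\ph$ only. It is constant because the translation by $\al$ is ergodic. \qed

\subsection{Diffusion on $\A^n$: proof of Theorem~\ref{t:diff}}

\pa Fix a smooth path $\gamma:[0,1]\to\R^n$ which meets each $O_i$. We first follow it with the help of a small external force.

\begin{lemma}\label{l:force}
Assume that the Hessian of $h$ is positive definite. For $\eps_0$ small, $\norm f_\ka<\eps_0$ and $T\geq\eps_0^{-3/2}$, the system
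$$
\dot\theta=\partial_rH,\qquad\dot r=-\partial_\theta H+T^{-1}\gamma'(t/T),\qquad H=h(r)+f(t\al,t,\theta,r),
$$
has a solution on $[0,T]$ with $|r(t)-\gamma(t/T)|\leq C\sqrt{\eps_0}$. The constant $C$ depends only on $h$ and $\gamma$.
\end{lemma}

\begin{proof}
The conclusion involves only a neighborhood of $\gamma$. After modifying $h$ outside a large ball, we may assume that its Hessian lies between two positive constants. Then $H$ is uniformly convex in $r$. Its Lagrangian $\mathcal L$ differs by at most $\eps_0$ from the Legendre transform $h^*$.

Minimize
$$
\int_0^T\big(\mathcal L(t,\theta,\dot\theta)-\gamma(t/T)\cdot\dot\theta\big)\,dt
$$
over all $H^1$ curves in $\T^n$. A minimizer exists, and with $r=\partial_{\dot\theta}\mathcal L$ its Euler--Lagrange equation is our system.

Fix $t_0$ and an interval $I\subset[0,T]$ of length $\eps_0^{-1/2}$ which contains it. Set $\gamma_0=\gamma(t_0/T)$ and $v_0=\nabla h(\gamma_0)$. On $I$ we have $\gamma(t/T)=\gamma_0+O(\eps_0)$. The function $h^*(v)-\gamma_0\cdot v$ exceeds its minimum by an amount comparable to $|v-v_0|^2$.

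The endpoints of $\theta|_I$ can be joined in $\T^n$ by a segment with constant velocity $v_0+O(\sqrt{\eps_0})$. Comparison with this segment gives
$$
c\int_I|\dot\theta-v_0|^2\leq C\eps_0\Big(|I|+\int_I|\dot\theta|\Big),\qquad\text{hence}\qquad\int_I|\dot\theta-v_0|^2\leq C\eps_0|I|.
$$
Since $\dot\theta=\nabla h(r)+O(\eps_0)$, we get $|r-\gamma_0|\leq C\sqrt{\eps_0}$ at some time in $I$. Since $|\dot r|\leq C\eps_0$, the same bound holds at $t_0$.
\end{proof}

\pa {\bf Proof of (i).} Openness follows from the continuous dependence of orbits on $f$. Choose $\eps_0$ so small that, for all large integers $T$, the points $x_s=(\theta(s),r(s))$, $0\leq s\leq T$, meet each $\T^n\times O_i$.

Fix $f\in B^\ka(\eps_0)$. Take a family transverse over the product of $\T^n$ with a large closed ball. By Gronwall's lemma, $x_{s+1}$ lies within $C/T$ of $G_{s\al,0}(x_s)$. By Lemma~\ref{l:var}(a), there are controls $u_s$ with
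$$
|u_s|\leq C/T,\qquad G_{s\al,u_s}(x_s)=x_{s+1}.
$$
Choose $\ka<b'<k$, and set
$$
a(\ph)=\sum_{s<T}\chi\big(T^{1/b'}(\ph-s\al)\big)\,u_s .
$$
By (\ref{eq:dio}), the supports are disjoint for $T$ large. Hence $a(s\al)=u_s$, and $\norm a_\ka\leq CT^{\ka/b'-1}\to0$. The points $x_s$ lie on one orbit of $h+f+P_a$, which proves density.

\pa {\bf Proof of (ii).} Let $W=\T^n\times\{|r|\leq R\}$ and $K=\T^n\times\{|r|\leq2R\}$. If $w$ is supported in $W$, then
$$
\osc_K(w)=\norm w^2-\frac{|\int w\,d\mu|^2}{\mu(K)}\geq\frac12\norm w^2 .
$$
By (\ref{eq:gap}), the operators $w\mapsto1_WQw$ have norm at most $1-c\sig^2$ on $L^2(W)$. Consequently
$$
\E_j\,\mu\{x_0:\ x_0,\dots,x_T\in W\}\leq\mu(W)\,e^{-c\sig^2T}\longrightarrow0 .
$$
So almost surely the set of points whose forward $F$-orbit stays in $\T^k\times W$ is null. Since $W$ is closed, the measure of this set is upper semicontinuous in $f$. It therefore vanishes on a prevalent $G_\delta$ set. We conclude by taking the intersection over all integers $R$. \qed

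\subsection{Mixing and Lyapunov exponents: proof of Theorem~\ref{t:mix}}

Here $K=U=M$ and $\eta=0$.

\pa {\bf Proof of (i).} Let $v_1,v_2$ be continuous, with $\int_Mv_2\,d\mu\equiv0$. Set
$$
Y_T(\ph)=\int_Mv_1(\ph,x_0)\,v_2(\ph+T\al,x_T)\,d\mu(x_0).
$$
By Lemma~\ref{l:dec}, $\E_jY_T$ decays faster than any power of $T$. Apply Lemma~\ref{l:conc} with $b$ close to $2\ka$. Almost surely,
\begin{equation}\label{eq:rate}
\int Y_T\,d\ph=O(T^{-\beta})\qquad\text{for every }\ \beta<\frac{k-2\ka}{4\ka}.
\end{equation}
A countable dense set of pairs gives the statement in $L^2$.

\pa {\bf Growth at one scale.} We turn to (ii). Use a metric compatible with the symplectic form, so that symplectic linear maps have norm at least $1$. Set
$$
\Lambda_T=\iint\log\Big\Vert\frac{\partial x_T}{\partial x_0}\Big\Vert\,d\ph\,d\mu(x_0).
$$
The integrand lies between $0$ and $CT$. We first prove that, for $T$ large,
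\begin{equation}\label{eq:grow}
\E_j\Lambda_T\geq c\sig^2T .
\end{equation}

The tangent maps form a controlled family on $TM$, for the product of $\mu$ with the symplectic volume of the fibers. Apply Lemma~\ref{l:var}(b) to $K_0=\{1\leq|\zeta|\leq4\}$, with $K'=\{\frac12\leq|\zeta|\leq8\}$. The family commutes with dilations, so the same inequality holds, with the same constant, for all the sets $K_i=2^iK_0$. Summing over $i\in\Z$ and using (\ref{eq:id}), we get for $w\in L^2(TM)$
$$
\norm w^2-\norm{Qw}^2\geq c\sig^2\sum_i\osc_{K_i}(w)\geq c\sig^2\norm{w(2\,\cdot)-w}^2\geq c\sig^2\norm w^2 .
$$
The second inequality holds because $\int_{2^i\leq|\zeta|\leq2^{i+1}}|w(2\zeta)-w(\zeta)|^2\leq2\,\osc_{K_i}(w)$. The third holds because $\norm{w(2\,\cdot)}=2^{-n}\norm w$.

Apply $T$ such operators to the indicator function of $\{|\zeta|\leq R\}$, and pair the result with that of $\{|\zeta|\leq1\}$. This gives
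$$
(\P_j\otimes\mu)\big(\norm{\partial x_T/\partial x_0}\leq R\big)\leq CR^ne^{-c\sig^2T}.
$$
For $R=e^{c\sig^2T/2n}$ the right side tends to $0$, which proves (\ref{eq:grow}).

\pa {\bf Doubling the time.} With the same $j=j(T)$, we claim that
\begin{equation}\label{eq:double}
\E_j\Lambda_{2T+1}\geq2\,\E_j\Lambda_T-C\log T .
\end{equation}
Let $A=\partial x_T/\partial x_0$. Let $\zeta$ be a unit vector such that $\norm A\zeta$ is the image by $A$ of a unit vector. Let $A'(y)$ be the derivative at $y$ of the map $x_{T+1}\mapsto x_{2T+1}$, and let $e(y)$ be a unit vector most expanded by $A'(y)$. These choices can be made measurably. If $\zeta'$ is the image of $\zeta$ by the step from $T$ to $T+1$, then
$$
\Big\Vert\frac{\partial x_{2T+1}}{\partial x_0}\Big\Vert\geq\norm A\ \norm{A'(x_{T+1})}\ \big|\langle\zeta',e(x_{T+1})\rangle\big| .
$$

Neither $\zeta$ nor the field $e$ depends on the variable $\xi_T$ of Lemma~\ref{l:ind}. Fix all the other variables. By Lemma~\ref{l:var}(a), the point $(x_{T+1},\zeta')\in TM$ lies in a ball of radius $C\sig$ and has density at most $C\sig^{-4n}$. The part of this ball where $|\langle\zeta',e\rangle|\leq t$ has volume at most $C\sig^{4n-1}t$. So this event has probability at most $Ct/\sig$, and the expectation of $\log|\langle\zeta',e\rangle|$ is at least $\log\sig-C$. By invariance of the measure, each of the two other factors contributes $\E_j\Lambda_T$. This proves (\ref{eq:double}).

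\pa {\bf Proof of (ii).} Since $k>6\ka$, we can choose $b$ and $\beta$ with
$$
2\ka<b<k-4\ka,\qquad\frac{2\ka}b<\beta<\min\Big(1,\frac{k-b}{2b}\Big).
$$
Set $\lambda_T=\Lambda_T/(T+1)$. Lemma~\ref{l:conc} applies both to $\Lambda_T$ and to $\Lambda_{2T+1}$, with $M_T=CT$. Almost surely, for all large $T$,
$$
\lambda_T\geq T^{-2\ka/b+o(1)}-O(T^{-\beta}),\qquad\lambda_{2T+1}\geq\lambda_T-O(T^{-\beta}).
$$
When the second inequality is iterated, the errors form a geometric series. Hence $\lim\lambda_S\geq\lambda_T-O(T^{-\beta})$, and this is positive for $T$ large.

For prevalent $H$ the map $F$ is also ergodic, by Theorem~\ref{t:erg}. By Kingman's theorem, the limit is then the top exponent along $M$ of almost every orbit. The map $F$ is $C^2$ and preserves volume, so its entropy is the integral of the sum of its positive exponents \cite{Pe}, which is positive. \qed

\subsection{Diffusion of the actions: proof of Theorem~\ref{t:clt}}

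Here $k>20\ka$. We use the kicked family on $K=U=\T^{2n}$, so that $\eta=0$. For $e\in\mathbb Q^n$, set
$$
X_s=e\cdot(r_{s+1}-r_s),\qquad S_T=\sum_{s<T}X_s,\qquad c_\ell(\ph)=\int X_0X_\ell\,d\mu(x_0),\qquad C_\ell=\int c_\ell\,d\ph .
$$
For fixed $\ph$, $X_s$ is a bounded function of $(x_s,u_s)$. It has zero mean in $x_s$, being a derivative with respect to $\theta_s$.

\pa {\bf The covariance matrix.} Take $b$ close to $2\ka$. The proof of (\ref{eq:rate}) gives $C_\ell=O(\ell^{-3})$ almost surely. Let $\Sigma_T=\iint(r_T-r_0)^{\otimes2}d\ph\,d\mu$. By polarization there is a symmetric matrix $\sf D$ with
$$
\Sigma_T=T\,{\sf D}+O(1),\qquad e\cdot{\sf D}e=C_0+2\sum_{\ell\geq1}C_\ell .
$$
Lemma~\ref{l:conc}, with $M_T=CT^2$, also gives $\Sigma_T=\E_j\Sigma_T+O(1)$.

To bound $\E_j\Sigma_T$ from below, let $y\in\R^n$ be small. Consider the functions on $\A^n$ such that $w(\theta,r+p)=e^{iy\cdot p}w(\theta,r)$ for $p\in\Z^n$, with the $L^2$ norm of a fundamental domain. The operators $Q$ preserve this space. The variance in (\ref{eq:id}) is periodic in $r$, and (\ref{eq:id}) holds on a fundamental domain.

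Apply Lemma~\ref{l:var}(b) on $\A^n$ to $K_1=\T^n\times[0,2]^n$. Comparing $w$ with its translates by the basis vectors gives $\osc_{K_1}(w)\geq c|y|^2\norm w^2$. Hence $\norm Q\leq1-c\sig^2|y|^2$ on this space. With $w=e^{iy\cdot r}$ we obtain
$$
\E_j\int\cos\big(y\cdot(r_T-r_0)\big)\,d\mu\leq\big(1-c\sig^2|y|^2\big)^{\lfloor T/2\rfloor}.
$$
The terms of second order at $y=0$ give $\E_j\Sigma_T\geq c\sig^2T\,{\rm Id}$. Thus $T{\sf D}\geq(c\sig^2T-O(1))\,{\rm Id}$. Since $\sig^2T\to\infty$, the matrix $\sf D$ is almost surely positive definite.

\pa {\bf The variance for a given phase.} We now change the exponent $b$. Choose $b,\nu,\nu'$ with
$$
16\ka<b<k-4\ka,\qquad\frac{2\ka}b<\nu<\min\Big(\frac18,\frac{k-b}{2b}\Big),\qquad2\nu<\nu'<\frac14 .
$$
Set $\ell_T=\lfloor T^\nu\rfloor$ and $B=\lfloor T^{\nu'}\rfloor$. Let $A_T$ denote the Birkhoff average over $T$ steps of the translation by $\al$, and define
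$$
Z_T=A_Tc_0+2\sum_{1\leq\ell\leq\ell_T}A_Tc_\ell .
$$
We claim that almost surely
\begin{equation}\label{eq:Z}
\int|\E_jZ_T-e\cdot{\sf D}e|\,d\ph\longrightarrow0 .
\end{equation}

First use the scale attached to the time $\ell^5$. At this scale $\sig^2\ell$ is a positive power of $\ell$, because $b>10\ka$. By Lemma~\ref{l:dec}, the variables $c_\ell(\ph+s\al)$, $s<\ell^5$, have means smaller than any power of $1/\ell$. By Lemma~\ref{l:ind}, two of them are independent when their indices differ by more than $\ell$. Hence $\E|A_{\ell^5}c_\ell(\ph)|^2\leq C\ell^{-4}$, and the numbers $m_\ell=\norm{A_{\ell^5}c_\ell}_{L^1}$ are almost surely summable.

Cutting $[0,T[$ into intervals of length $\ell^5$ gives $\norm{A_Tc_\ell}_{L^1}\leq m_\ell+C\ell^5/T$. Moreover $\ell_T^6/T\to0$, and $A_Tc_\ell\to C_\ell$ in $L^1$ for each fixed $\ell$. Therefore $Z_T\to e\cdot{\sf D}e$ in $L^1(\T^k)$, almost surely.

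Finally, for each rational $z$, apply Lemma~\ref{l:conc} to $|Z_T-z|$, with $M_T=C\ell_T$. Almost surely,
$$
\int|\E_jZ_T-z|\,d\ph\leq\E_j\int|Z_T-z|\,d\ph=\int|Z_T-z|\,d\ph+o(1).
$$
Letting $z$ tend to $e\cdot{\sf D}e$ proves (\ref{eq:Z}).

\pa {\bf Convergence in law.} We use Bernstein's method of blocks. Fix $\ph$, and let $\E$ now denote expectation under $\P_j\otimes\mu$. The errors in this computation are uniform in $\ph$ and in the variables of the other scales.

Cut $[0,T[$ into blocks of length $B$, separated by gaps of length $\ell_T$. By Lemma~\ref{l:dec}, covariances across a lag of at least $\ell_T$ are smaller than any power of $1/T$. The number of times outside the blocks is $O(T\ell_T/B+B)$. The sum of the corresponding $X_s$ thus has variance $O(T\ell_T^2/B+B\ell_T)=o(T)$, and can be discarded.

Let $S^{(i)}$ be the sum over the $i$-th block. By Lemma~\ref{l:dec}, applied once at each gap, the characteristic function of $\sum_iS^{(i)}$ factorizes up to $o(1)$. Each factor is
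$$
\E\exp\big(\sqrt{-1}\,S^{(i)}/\sqrt T\big)=\exp\big(-\E(S^{(i)})^2/2T\big)+O(B^3T^{-3/2}).
$$
These errors add up to $O(B^2T^{-1/2})=o(1)$.

We have $\E X_sX_{s+\ell}=\E_jc_\ell(\ph+s\al)$. Among the pairs $(s,s+\ell)$ with $s<T$ and $\ell\leq\ell_T$, only $o(T)$ are not contained in one block. Hence
$$
\frac1T\sum_i\E(S^{(i)})^2=\E_jZ_T(\ph)+o(1).
$$
Integrate over $\ph$ and use (\ref{eq:Z}). Almost surely,
$$
\E_j\iint e^{iS_T/\sqrt T}\,d\ph\,d\mu\longrightarrow\exp\big(-\tfrac12\,e\cdot{\sf D}e\big).
$$
By Lemma~\ref{l:conc} with $M_T=1$, the same limit holds without $\E_j$.

The characteristic functions of $(r_T-r_0)/\sqrt T$ thus converge at every rational point $e$. They are equicontinuous, since $\Sigma_T/T$ is bounded, so they converge everywhere. \qed

\appendix
\section{A Poincar\'e inequality}

\begin{lemma}\label{l:poinc}
Let $K$ be a compact connected subset of a $q$-dimensional Riemannian manifold with a smooth volume $\mu$, and let $K''$ be a compact neighborhood of $K$. For $\eps$ small and $w\in L^2(K'')$,
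$$
I:=\iint_{y,y'\in K'',\ {\rm dist}(y,y')<\eps}|w(y)-w(y')|^2\,d\mu(y)\,d\mu(y')\geq c\,\eps^{q+2}\,\osc_K(w).
$$
\end{lemma}

\begin{proof}
Cover $K$ by finitely many open coordinate cubes contained in $K''$, each of which meets $K$ and is relatively compact in its chart. On each of them, $\mu$ and the distance are comparable to the Euclidean ones.

Divide one such cube $\mathcal C$ into equal cubes $\Gamma$ of side comparable to $\eps$, so small that the union of two adjacent ones has diameter less than $\eps$. Let $w_\Gamma$ be the mean of $w$ on $\Gamma$. Then
$$
I\geq c\,\eps^q\sum_\Gamma\int_\Gamma|w-w_\Gamma|^2+c\,\eps^{2q}\sum_{\Gamma\sim\Gamma'}|w_\Gamma-w_{\Gamma'}|^2 .
$$
The Poincar\'e inequality on a discrete box of side $O(1/\eps)$ reads
$$
\sum_\Gamma|w_\Gamma-w_{\mathcal C}|^2\leq C\eps^{-2}\sum_{\Gamma\sim\Gamma'}|w_\Gamma-w_{\Gamma'}|^2 .
$$
Hence $\int_{\mathcal C}|w-w_{\mathcal C}|^2\leq C\eps^{-q-2}I$. For two overlapping cubes, it follows that $|w_{\mathcal C}-w_{\mathcal C'}|^2\leq C\eps^{-q-2}I$. Since $K$ is connected, any two cubes are joined by a chain of overlapping ones, and the lemma follows.
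\end{proof}

\end{document}
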